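# The Communication Complexity of Distributed Convex Optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two parties each hold a strongly convex function on $\mathbb R^d$ with condition number $\kappa$, and want the minimizer of the sum to accuracy $\varepsilon$. Let $T=\sqrt\kappa\,\ln(1/\varepsilon)$. We prove that every protocol must exchange $\Omega(d\min\{d,T\})$ bits, even for quadratics. For $d\ge T$ we give a matching protocol, so the complexity is $\Theta(d\sqrt\kappa\log(1/\varepsilon))$. We also prove that $\Omega(T)$ rounds are necessary, even when messages may have length exponential in $d/(\kappa T)$. Neither bound restricts what the parties compute or send. These results answer questions of Arjevani and Shamir and of Alistarh and Korhonen. At inverse-polynomial accuracy they close, up to logarithms, the gap left by Tsitsiklis and Luo in 1987. They also make the standard lower bounds for static and time-varying networks unconditional.

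## 1. Introduction

Hamedani and Aybat [1] study decentralized minimization of a strongly convex function under private constraints. They obtain an $O(1/k^2)$ rate and compare it with a lower bound for centralized first-order methods. Such a comparison does not determine how much communication is necessary. An agent knows its whole function and need not send gradients. It could send a Hessian sketch, a preconditioner, or any other encoding of its data. We prove lower bounds that cover all such methods.

### The model

Alice knows $f_A$ and Bob knows $f_B$. They share random coins and have unlimited computing power. A message may be any measurable function of the sender's input, the coins, and earlier messages. In one *round*, each party sends a message. One designated party outputs $\hat x$.

The *cost* is the worst-case total number of bits. As usual, once the coins are fixed, a protocol of cost $S$ has at most $2^S$ transcripts. The inputs producing a given transcript form a product set, called a *rectangle*. A protocol for a promise problem is extended arbitrarily to other inputs, at the same cost.

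In problem $\mathsf P(d,\kappa)$, both functions are $1$-strongly convex and $\kappa$-smooth on $\mathbb R^d$. The minimizer $x^\star$ of $f=f_A+f_B$ is promised to satisfy
$$\|x^\star\|\le1,\qquad \|\nabla f_A(x^\star)\|\le\sqrt\kappa. \tag{1}$$
These conditions bound the primal and dual solutions. Imposing them only strengthens a lower bound.

A protocol has *error* $\varepsilon$ if $\mathbb E\|\hat x-x^\star\|^2\le\varepsilon^2$ on every promised input. Since $f(x)-f(x^\star)\ge\|x-x^\star\|^2$, our lower bounds also apply to expected suboptimality $\varepsilon^2$.

Throughout,
$$T=\sqrt\kappa\,\ln(1/\varepsilon),$$
and we assume $\varepsilon\le\varepsilon_0$, $\kappa\ge\kappa_0$ and $d\ge d_0$ for suitable absolute constants.

### Previous results

**Bits.** Tsitsiklis and Luo [2] proved a lower bound of $\Omega(d\log(1/\varepsilon))$. For Lipschitz convex functions they gave an upper bound of $O(d^2\log^2(d/\varepsilon))$. Alistarh and Korhonen [3] extended the lower bound to randomized protocols and many machines. Their bound does not grow with $\kappa$, and they pose the dependence on $\kappa$ as an open problem.

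Vempala, Wang and Woodruff [4] proved bounds quadratic in $d$ for solving linear systems exactly, with no bound on the conditioning. Ghadiri et al. [5] obtained a dependence on $\log\kappa$ for protocols with few rounds. Accelerated compressed methods [6] use $\tilde O(dT)$ bits.

**Rounds.** Arjevani and Shamir [7] proved an $\Omega(T)$ bound for algorithms satisfying a linear-span assumption. Without that assumption they could treat one round only, and they asked for assumption-free bounds for multiple rounds. The network lower bounds of Scaman et al. [8] and Kovalev et al. [9] also restrict the algorithm, as do recent refinements [10, 11].

Matrix–vector query lower bounds [12, 13] cover arbitrary randomized algorithms. They do not apply when each party can read its entire matrix.

### New results

**Theorem 1 (bits).** Every protocol for $\mathsf P(d,\kappa)$ with error $\varepsilon$ has cost $\Omega(d\min\{d,T\})$, even if $f_A$ and $f_B$ are quadratic. Conversely, there is a protocol with error $\varepsilon$, $O(T)$ rounds and cost $O((d+\log T)T)$. In particular, for $d\ge T$ the optimal cost is
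$$\Theta\big(d\sqrt\kappa\,\log(1/\varepsilon)\big).$$

The lower bound allows any number of rounds. The next theorem shows that much longer messages do not reduce the number of rounds.

**Theorem 2 (rounds).** There is an absolute constant $C$ with the following property. Suppose a protocol for $\mathsf P(d,\kappa)$ has cost $S$ and achieves $\|\hat x-x^\star\|\le\varepsilon$ with probability at least $2/3$. If $d\ge C\kappa T\ln(S+T)$, then it uses at least $\lfloor T/32\rfloor$ rounds.

Section 6 derives bounds for other function classes and for networks. In particular, Lipschitz convex minimization to accuracy $1/\mathrm{poly}(d)$ needs $\Omega(d^2)$ bits.

**Scope.** For $d<T$, Theorem 1 matches the bound $O(d^2\log^2(d\kappa/\varepsilon))$ obtained from [2] only up to the logarithmic factors.

Theorem 1 is stated for mean-square error. A protocol that is $\varepsilon$-accurate with probability $1-\delta$ has error at most $\sqrt{\varepsilon^2+4\delta}$ after projection onto the unit ball. For success probability $2/3$ and $\varepsilon\le\varepsilon_0/6$, constantly many repetitions therefore give the bound $\Omega(d\min\{d,\sqrt\kappa\})$. We do not prove the extra factor $\log(1/\varepsilon)$ for bits in that case.

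**Method.** For Theorem 1, the parties hold random unitary matrices $U$ and $V$, and the minimizer is a power series in $VU$. We split each power into irreducible representations of the unitary group. A constant fraction of the $k$-th power lies in representations close to the $k$-th exterior power. We show that these have exponentially small correlation with every protocol of cost $o(dk)$. For Theorem 2, we encode pointer chasing over an exponentially large alphabet in a well-conditioned convex function.

## 2. A moment inequality on the unitary group

For a partition $\lambda$ with at most $n$ rows, let $\pi_\lambda$ be the corresponding irreducible unitary representation of $\mathrm U(n)$. It extends polynomially and multiplicatively to all $n\times n$ matrices. Its character is the Schur polynomial $s_\lambda$, and its dimension is $s_\lambda(1^n)$.

We use Schur orthogonality, Pieri's rule, and the following standard facts [14].

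- **Hook-content formula.** $s_\lambda(1^m)=H_\lambda^{-1}\prod_{(i,j)\in\lambda}(m+j-i)$. The hook product $H_\lambda$ is the same for $\lambda$ and its transpose $\lambda'$.
- **Branching.** $s_\lambda(1^{m+p})=\sum_{\mu\subseteq\lambda}s_\mu(1^m)s_{\lambda/\mu}(1^p)$. Here $s_{\lambda/\mu}(1^p)$ counts semistandard tableaux of shape $\lambda/\mu$ with entries at most $p$.
- **Power sums.** For the *hooks* $\nu(k,a)=(a+1,1^{k-a-1})$ and $k\le n$,
$$\operatorname{tr}X^k=\sum_{a=0}^{k-1}(-1)^{k-a-1}\operatorname{tr}\pi_{\nu(k,a)}(X). \tag{2}$$

Moment inequalities have been used to control rectangles in, for example, [15, 16]. Comparing matrix ensembles through the Gram–Schmidt process is an idea used in [17]. We need an estimate specific to tall hooks, valid for degrees and moments proportional to $n$.

**Lemma 3.** Let $1\le k,p\le n/100$ and $0\le a\le k/100$ be integers, and put $\nu=\nu(k,a)$. For any matrix $M$, let $F(X)=\operatorname{tr}(M\pi_\nu(X))$. If $U$ is Haar distributed in $\mathrm U(n)$, then
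$$\|F(U)\|_{L^{2p}}\le e^{-k/50}\|M\|_{\rm HS}.$$

*Proof.* Normalize $\|M\|_{\rm HS}=1$. Put $b=k-a$ and $N=100n$. Let $X$ be the upper-left $n\times n$ block of a Haar matrix $Z\in\mathrm U(N)$. We prove
$$\|F(X)\|_{L^{2p}}^2\le253^{-b}, \tag{3}$$
$$\|F(U)\|_{L^{2p}}^2\le228^k\|F(X)\|_{L^{2p}}^2. \tag{4}$$
These suffice, because $b\ge0.99k$ and $\ln228-0.99\ln253<-1/25$.

*Proof of (3).* Decompose $\pi_\nu^{\otimes p}$ unitarily into irreducibles $\pi_\lambda$ with multiplicities $m_\lambda$. Then
$$F(X)^p=\sum_\lambda\operatorname{tr}(B_\lambda\pi_\lambda(X)),$$
where $B_\lambda$ is a sum of $m_\lambda$ diagonal blocks of $M^{\otimes p}$. By Cauchy–Schwarz, $\sum_\lambda\|B_\lambda\|_{\rm HS}^2/m_\lambda\le1$.

The matrix $\pi_\lambda(X)$ is a principal block of the representation $\lambda$ of $\mathrm U(N)$ evaluated at $Z$, as one sees by realizing both inside tensor powers. Schur orthogonality on $\mathrm U(N)$ therefore gives
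$$\mathbb E|F(X)|^{2p}=\sum_\lambda\frac{\|B_\lambda\|_{\rm HS}^2}{s_\lambda(1^N)}\le\max_\lambda\frac{m_\lambda}{s_\lambda(1^N)}. \tag{5}$$
Every $\lambda$ here has at most $n$ rows.

By Pieri's rule, $\pi_\nu$ is contained in $\wedge^b\otimes\operatorname{Sym}^a$. Apply that rule to $p$ copies of $\wedge^b$ and then to $p$ copies of $\operatorname{Sym}^a$. The resulting multiplicity of $\pi_\lambda$ counts pairs of semistandard tableaux of shapes $\mu'$ and $\lambda/\mu$, with weights $(b,\dots,b)$ and $(a,\dots,a)$. Hence
$$m_\lambda\le\sum_{\mu\subseteq\lambda,\ |\mu|=bp}s_{\mu'}(1^p)\,s_{\lambda/\mu}(1^p).$$
Compare this term by term with the branching formula for $m=N-p$. Shapes $\mu$ with more than $p$ columns contribute zero. Maximizing over the remaining shapes,
$$\frac{m_\lambda}{s_\lambda(1^N)}\le\max_\mu\frac{s_{\mu'}(1^p)}{s_\mu(1^{N-p})}=\max_\mu\prod_{(i,j)\in\mu}\frac{p+i-j}{N-p+j-i}. \tag{6}$$

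Each denominator is at least $98.99n$. In a column of height $h\le n$, the numerators have product at most $\prod_{i=0}^{h-1}(p+i)\le\Gamma^h$, where $\Gamma$ is the geometric mean of $p,\dots,p+n-1$. Moreover,
$$\Gamma\le n\exp\int_{0.01}^{1.01}\ln t\,dt<0.39n.$$
So (6) is at most $(0.39/98.99)^{bp}\le253^{-bp}$. With (5), this proves (3).

*Proof of (4).* Let $R$ be the upper triangular factor, with positive diagonal, in the QR decomposition of $X$. The law of $X$ is invariant under left and right multiplication by $\mathrm U(n)$. So if $U,Q$ are Haar and $U,Q,R$ are independent, then $UQRQ^*$ has the law of $X$. By Schur's lemma,
$$\mathbb E\,\pi_\nu(QRQ^*)=\gamma I,\qquad\gamma=\frac{\mathbb E\,s_\nu(R_{11},\dots,R_{nn})}{s_\nu(1^n)}.$$
Thus $\mathbb E[F(UQRQ^*)\mid U]=\gamma F(U)$, and Jensen's inequality gives $\gamma\|F(U)\|_{L^{2p}}\le\|F(X)\|_{L^{2p}}$.

The symmetric polynomial $s_\nu$ has degree $k\le n$ and nonnegative coefficients. Muirhead's inequality gives
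$$\gamma\ge\mathbb E\prod_{i\in J}R_{ii},$$
where $J$ is an independent uniformly random $k$-subset of $[n]$.

To estimate this, take an $N\times n$ standard complex Gaussian matrix with QR decomposition $YL$. We may take $X$ to be the top block of $Y$. Then $R$ is independent of $L$, and $RL$ is the triangular factor of an $n\times n$ Gaussian matrix.

For a Gaussian matrix with $m$ rows, the diagonal entries of the triangular factor are independent. The $i$-th is distributed as $\sqrt{g_{m-i+1}}$, where $g_j\sim\mathrm{Gamma}(j,1)$. Also $\sqrt{j-1/2}\le\mathbb E\sqrt{g_j}\le\sqrt j$. For fixed $J$ it follows that
$$\mathbb E\prod_{i\in J}R_{ii}=\frac{\mathbb E\prod_{i\in J}(RL)_{ii}}{\mathbb E\prod_{i\in J}L_{ii}}\ge\prod_{i\in J}\sqrt{\frac{n-i+1/2}{N}}.$$

Now draw $J$ one element at a time. At each draw, the conditional mean of $\sqrt{n-i+1/2}$ is at least the mean of its $n-k$ smallest values. By concavity of the square root, that mean is at least $\frac23\sqrt{n-k}$. Hence
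$$\gamma^2\ge\Big(\frac{4(n-k)}{9N}\Big)^k\ge228^{-k}.\qquad\square$$

From now on, $U,V$ are independent Haar matrices in $\mathrm U(n)$ and $W=VU$. Let $v$ be the first coordinate vector and $p=\lfloor n/100\rfloor$. For random vectors, write $\|g\|_2^2=\mathbb E\|g\|^2$.

**Lemma 4.** For $1\le k\le n/100$ there is an $L^2$-orthogonal decomposition $W^kv=\sum_{a=0}^{k-1}\Phi_{k,a}(W)$ with the following properties.

1. $\Phi_{k,a}(e^{i\theta}W)=e^{ik\theta}\Phi_{k,a}(W)$.
2. $\|\Phi_{k,a}\|_2^2\ge0.99/k$.
3. Let $a\le k/100$. Suppose $g(U,V)$ takes values in the unit ball of $\mathbb C^n$ and is constant on each cell of a partition into at most $2^S$ rectangles. Then
$$|\mathbb E\,g^*\Phi_{k,a}(W)|\le e^{-k/25}\,2^{S/(2p)}.$$

*Proof.* Let $\nu=\nu(k,a)$, and let $\dot\pi_\nu$ be the derivative of $\pi_\nu$ at the identity. Since $\pi_\nu$ is a restriction of the $k$-th tensor power, $\|\dot\pi_\nu(A)\|_{\rm op}\le k\|A\|_{\rm op}$. Define $\Phi_{k,a}$ by
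$$u^*\Phi_{k,a}(W)=\frac{(-1)^{k-a-1}}{k}\operatorname{tr}\big(\pi_\nu(W)\,\dot\pi_\nu(vu^*)\big),\qquad u\in\mathbb C^n. \tag{7}$$
Substituting $X=W(I+tvu^*)$ in (2) and differentiating at $t=0$ gives the decomposition. Its terms are orthogonal by Schur orthogonality. Property 1 holds by homogeneity.

For property 2, let $E_{ij}$ be the matrix units. The Casimir operator $\sum_{i,j}\dot\pi_\nu(E_{ij})\dot\pi_\nu(E_{ji})$ acts as the scalar
$$C_\nu=nk+2\sum_{(i,j)\in\nu}(j-i)\ge k(n-k+1).$$
Schur orthogonality and symmetry among the coordinates give
$$\|\Phi_{k,a}\|_2^2=\frac{\sum_j\|\dot\pi_\nu(E_{1j})\|_{\rm HS}^2}{k^2s_\nu(1^n)}=\frac{C_\nu}{k^2n}\ge\frac{0.99}{k}.$$

For property 3, Lemma 3, Hölder's inequality and duality show that every measurable $\mathcal A\subseteq\mathrm U(n)$ satisfies
$$\|\mathbb E[1_{\mathcal A}(U)\pi_\nu(U)]\|_{\rm HS}\le e^{-k/50}\Pr(\mathcal A)^{1-1/(2p)}.$$
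On a rectangle $\mathcal R=\mathcal A\times\mathcal B$, independence gives
$$\mathbb E[1_{\mathcal R}\pi_\nu(W)]=\mathbb E[1_{\mathcal B}\pi_\nu(V)]\;\mathbb E[1_{\mathcal A}\pi_\nu(U)].$$
Use (7) and the inequality $|\operatorname{tr}(BAM)|\le\|B\|_{\rm HS}\|A\|_{\rm HS}\|M\|_{\rm op}$. The cell $\mathcal R$ then contributes at most $e^{-k/25}\Pr(\mathcal R)^{1-1/(2p)}$. The cell probabilities sum to one, so concavity gives $\sum_{\mathcal R}\Pr(\mathcal R)^{1-1/(2p)}\le2^{S/(2p)}$. $\square$

## 3. The lower bound in Theorem 1

Let $n=\lfloor d/4\rfloor$. If $T>n/20$, decrease $\kappa$ and increase $\varepsilon$ within their allowed ranges until $T=n/20$. This is possible for large $d_0$, and it only makes the problem easier. So it suffices to prove $S=\Omega(nT)$ when $T\le n/20$.

**The instance.** Identify $\mathbb R^{4n}$ with the pairs $x=(y,z)\in\mathbb C^n\times\mathbb C^n$. On any leftover coordinates, both parties use $\frac12\|\cdot\|^2$. Put
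$$q=\frac{\sqrt\kappa-1}{\sqrt\kappa+1},\qquad r=q^2,\qquad\beta=\sqrt{\varepsilon(1-r^2)}.$$
Alice receives $U$ and Bob receives $V$. Their functions are given by
$$(1-q)^2f_A=\|z-qUy\|^2+\tfrac{1-q^2}{2}(\|y\|^2-\|z\|^2),$$
$$(1-q)^2f_B=\|y-qVz-\beta v\|^2-\tfrac{1-q^2}{2}(\|y\|^2-\|z\|^2).$$
Each right-hand side has Hessian eigenvalues $(1\pm q)^2$. So $f_A$ and $f_B$ are $1$-strongly convex and $\kappa$-smooth. Their sum is minimized where both residuals vanish:
$$z^\star=qUy^\star,\qquad y^\star=\beta(I-rW)^{-1}v=\beta\sum_{k\ge0}r^kW^kv. \tag{8}$$
At this point $\nabla f_A=\sqrt\kappa\,(y^\star,-z^\star)$. Hence the promise (1) holds whenever $\|y^\star\|^2\le1/2$.

Write $r=e^{-1/\tau}$. For large $\kappa$ we have $\sqrt\kappa/5\le\tau\le\sqrt\kappa/4$, and $n(1-r^2)\ge n/\tau\ge4$.

**Removing the promise.** Expanding (8) gives
$$\|y^\star\|^2=\varepsilon\sum_{j\in\mathbb Z}r^{|j|}\,v^*W^jv.$$
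The terms are orthogonal in $L^2$, because $W$ and $e^{i\theta}W$ have the same law. For $j\ne0$, conjugation invariance and the identity $\mathbb E|\operatorname{tr}W^j|^2=\min\{|j|,n\}$ [18] give
$$\mathbb E|v^*W^jv|^2=\frac{n+\mathbb E|\operatorname{tr}W^j|^2}{n(n+1)}\le\frac2n.$$
Therefore
$$\mathbb E\|y^\star\|^4\le\varepsilon^2\Big(1+\frac4{n(1-r^2)}\Big)\le2\varepsilon^2.$$

Take a protocol with error $\varepsilon$ and cost $S$. Let $\hat y$ be the first block of its output, projected onto the unit ball. When $\|y^\star\|^2>1/2$, we have $\|\hat y-y^\star\|^2\le(1+\|y^\star\|)^2\le12\|y^\star\|^4$. Averaging over all inputs and coins,
$$\mathbb E\|\hat y-y^\star\|^2\le25\varepsilon^2.$$

Let the output party announce the point $g$ nearest to $\hat y$ in an $\varepsilon$-net of the unit ball. The cost becomes
$$S'\le S+2n\log_2(3/\varepsilon)+1.$$
Fix the coins so that $\|g-y^\star\|_2\le6\varepsilon$. Now $g$ is constant on the cells of a partition into at most $2^{S'}$ rectangles.

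**A part of the solution that is expensive to learn.** Let $K=\lceil\frac\tau4\ln(1/\varepsilon)\rceil$. Then
$$K\ge T/20,\qquad 2K\le n/100,\qquad r^2\sqrt\varepsilon\le r^{2K}\le\sqrt\varepsilon.$$
Define
$$\Psi=\beta\sum_{k=K}^{2K-1}r^k\sum_{0\le a\le k/100}\Phi_{k,a}(W).$$
Terms of different degrees are orthogonal, by property 1 of Lemma 4. So $\Psi$ is a partial sum of an orthogonal expansion of $y^\star$, and $\mathbb E\,(y^\star)^*\Psi=\|\Psi\|_2^2$.

Each inner sum has at least $k/100$ terms. Property 2 gives
$$\|\Psi\|_2^2\ge0.0099\,\varepsilon\,r^{2K}(1-r^{2K})\ge\varepsilon^{3/2}/400.$$
For small $\varepsilon_0$ this implies $6\varepsilon\le\frac12\|\Psi\|_2$. By Cauchy–Schwarz,
$$|\mathbb E\,g^*\Psi|\ge\|\Psi\|_2^2-6\varepsilon\|\Psi\|_2\ge\varepsilon^{3/2}/800.$$

On the other hand, $\Psi$ has at most $K^2$ terms, each with coefficient at most one. Property 3 gives
$$\varepsilon^{3/2}/800\le K^2e^{-K/25}\,2^{S'/(2p)}.$$
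Take logarithms and use $\ln(1/\varepsilon)\le20K/\sqrt\kappa$. For large $\kappa_0$, which also makes $K$ large, we obtain $S'/(2p)\ge K/50$. Thus $S'\ge nK/5000$.

Finally, $S'-S=O(nK/\sqrt\kappa)$. Hence $S\ge nK/10^4=\Omega(nT)$. $\square$

**Remark.** The equations $z=qUy$ and $y=qVz+\beta v$ form a square linear system with singular values in $[1-q,1+q]$. Each party holds half of the equations. So the bound also applies to solving row-partitioned linear systems of condition number at most $\sqrt\kappa$. For streaming algorithms that read one equation at a time, it bounds the number of passes times the memory.

## 4. The upper bound in Theorem 1

We combine Douglas–Rachford splitting with unbiased rounding of the kind used in [19].

For $i\in\{A,B\}$ let $R_i=2\operatorname{prox}_{f_i/\sqrt\kappa}-I$. This map is $q$-Lipschitz, with $q$ as in Section 3 [20]. Hence $\mathcal C(u_1,u_2)=(R_Bu_2,R_Au_1)$ is a $q$-contraction. Its fixed point is
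$$u^\star=(x^\star+w,\ x^\star-w),\qquad w=\nabla f_A(x^\star)/\sqrt\kappa.$$
By (1), $\|u^\star\|\le2$.

The parties maintain a common vector $u$, initially zero. In each round, each party computes the half $\Delta_i$ of $\Delta=\mathcal C(u)-u$ that depends on its own function.

Put $\sigma=\varepsilon/\sqrt\kappa$. The party takes the largest $h=2^j\sigma$, with integer $j\ge0$, such that $h\le\max\{\|\Delta_i\|,\sigma\}$. It rounds each coordinate of $\Delta_i$, without bias, to an adjacent multiple of $h/\sqrt d$, and sends the result $\hat\Delta_i$. Both parties then set $u^+=u+\hat\Delta/2$.

The total rounding variance is at most $(\|\Delta\|^2+2\sigma^2)/4$. By the parallelogram identity, conditionally on $u$,
$$\begin{aligned}\mathbb E\|u^+-u^\star\|^2&\le\tfrac12\|u-u^\star\|^2+\tfrac12\|\mathcal C(u)-u^\star\|^2-\tfrac14\|\Delta\|^2+\tfrac1{16}(\|\Delta\|^2+2\sigma^2)\\&\le\Big(1-\frac1{2\sqrt\kappa}\Big)\|u-u^\star\|^2+\frac{\sigma^2}8.\end{aligned}$$
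After $O(T)$ rounds, the output $(u_1+u_2)/2$ has error $\varepsilon$.

A message consists of $j$ and an integer vector of norm at most $3\sqrt d$. There are $2^{O(d)}$ such vectors. On every execution $\|u-u^\star\|\le2^{O(T)}$, because $\|\hat\Delta_i\|\le2\|\Delta_i\|+\sigma$. So $j=O(T)$, and each message takes $O(d+\log T)$ bits. $\square$

## 5. Proof of Theorem 2

### Pointer chasing

Let $\phi_1,\dots,\phi_K:[N]\to[N]$ be independent uniformly random maps. Alice holds those with odd index and Bob those with even index. Put $a_0=1$ and $a_k=\phi_k(a_{k-1})$. The next lemma is a version of the bound of Nisan and Wigderson [21]. We include a proof.

**Lemma 5.** Let $k\le K$. A protocol with cost $S$ and at most $k-2$ rounds guesses $a_k$ with probability at most
$$\frac1N+k\sqrt{\frac{S+k\log_2N}{N}}.$$

*Proof.* Fix the coins. Add empty rounds if necessary, and let the guess be announced in round $k-1$. Let $Z_t$ consist of the messages of the first $t$ rounds together with $a_1,\dots,a_t$. Each value of $Z_t$ defines a rectangle, so the two inputs are independent given $Z_t$.

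Let $\delta_t$ be the expected total variation distance between the law of $a_{t+1}$ given $Z_t$ and the uniform law. Then $\delta_0=0$.

Let $t\le k-2$, and suppose Alice holds $\phi_{t+1}$; the other case is symmetric. Let $M$ be Bob's message in round $t+1$. Let $\zeta(j)$ be the distance from uniform of the law of $\phi_{t+2}(j)$ given $(Z_t,M)$.

Given $Z_t$, Alice's message and $a_{t+1}$ are jointly independent of Bob's input. Therefore
$$\delta_{t+1}=\mathbb E\,\zeta(a_{t+1})\le\delta_t+\frac1N\sum_j\mathbb E\,\zeta(j).$$
The values $\phi_{t+2}(j)$ are independent, so
$$\sum_jI\big(\phi_{t+2}(j);Z_t,M\big)\le H(Z_t,M)\le S+k\log_2N.$$
By the inequalities of Pinsker and Jensen, $\delta_{t+1}\le\delta_t+\sqrt{(S+k\log_2N)/N}$. The guess is a function of $Z_{k-1}$, so it is correct with probability at most $1/N+\delta_{k-1}$. $\square$

### Encoding the pointers in a convex function

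As in the chain construction of [7], the parties hold alternate links of a chain. Here each link is a polytope that encodes an entire map $\phi_k$. In this section, set
$$\eta=\kappa^{-1/2},\quad\theta=1-2\eta,\quad q=1-4\eta,\quad L=\kappa-1,$$
$$K_0=\lfloor T/32\rfloor,\quad K=2K_0,\quad N=\lceil S+T\rceil^4,\quad\ell=\lceil4\kappa\ln N\rceil.$$

There are unit vectors $u_1,\dots,u_N\in\mathbb R^\ell$ with $|\langle u_a,u_b\rangle|\le\eta$ for $a\ne b$. Indeed, normalized random sign vectors fail with probability less than $N^2e^{-\ell\eta^2/2}\le1$.

The variable is $x=(x_0,\dots,x_K)$ with $x_k\in\mathbb R^\ell$. Its dimension is at most $C\kappa T\ln(S+T)$, and we pad to dimension $d$ as before.

Put $\xi_k=\sqrt\eta\,q^k$. Define positive numbers $w_K,\dots,w_1$ by
$$w_{K+1}=0,\qquad\theta w_k=2\xi_k+w_{k+1}. \tag{9}$$
Since $q(1+2\eta)\le\theta$, backward induction gives $w_k\le\xi_{k-1}/\eta$. Let
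$$\alpha_k=\xi_{k-1}-w_k/L,\qquad\beta_k=\xi_k+\theta w_k/L.$$
Then $\alpha_k\ge\beta_k>0$, because $\alpha_k-\beta_k\ge\xi_{k-1}\big(4\eta-2/(\eta L)\big)\ge0$. Define
$$P_k=\operatorname{conv}\{(\alpha_ku_a,\ \beta_ku_{\phi_k(a)}):a\in[N]\},$$
$$\psi_k(x)=\frac L2\operatorname{dist}^2\big((x_{k-1},x_k),P_k\big).$$
The two functions are
$$f_A=\tfrac12\|x\|^2+\sum_{k\text{ odd}}\psi_k,\qquad f_B=\tfrac12\|x\|^2+\sum_{k\text{ even}}\psi_k-(2\xi_0+w_1)\langle u_{a_0},x_0\rangle.$$
Each party can build its function from its own maps. Each $\psi_k$ is convex and $L$-smooth, and the terms held by one party involve disjoint blocks. So both functions are $1$-strongly convex and $\kappa$-smooth.

**Lemma 6.** The minimizer is given by $x_k^\star=\xi_ku_{a_k}$, and it satisfies (1).

*Proof.* Consider the point $(\alpha_ku_{a_{k-1}},\beta_ku_{a_k})\in P_k$. The pair $(x_{k-1}^\star,x_k^\star)$ equals this point plus $(w_k/L)\,n_k$, where
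$$n_k=(u_{a_{k-1}},\,-\theta u_{a_k}).$$
For every $b\ne a_{k-1}$,
$$\Big\langle n_k,\big(\alpha_k(u_b-u_{a_{k-1}}),\ \beta_k(u_{\phi_k(b)}-u_{a_k})\big)\Big\rangle\le-\alpha_k(1-\eta)+\theta\beta_k(1+\eta)\le0.$$
So $n_k$ lies in the normal cone of $P_k$ at this point, which is therefore the projection of $(x_{k-1}^\star,x_k^\star)$. It follows that $\nabla\psi_k(x^\star)$ equals $w_kn_k$ on blocks $k-1$ and $k$.

For $k\ge1$, block $k$ of $\nabla f(x^\star)$ is $(2\xi_k-\theta w_k+w_{k+1})u_{a_k}$, which vanishes by (9). The linear term in $f_B$ makes block $0$ vanish too. Hence $x^\star$ is the minimizer.

Also $\|x^\star\|^2\le\eta/(1-q^2)\le1/4$. Block $k$ of $\nabla f_A(x^\star)$ has norm $\xi_k+w_{k+1}\le2\sqrt\kappa\,\xi_k$. This proves (1). $\square$

### Completing the proof

Decode each block $\hat x_k$ of the output to the nearest vector $\xi_ku_a$. Distinct vectors $u_a$ are at distance at least one. Since $q\ge e^{-8\eta}$ and $K\le T/16$, we have $\xi_k^2\ge\eta\varepsilon$ for all $k\le K$. So each wrongly decoded block contributes at least $\eta\varepsilon/4$ to $\|\hat x-x^\star\|^2$.

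If $\|\hat x-x^\star\|\le\varepsilon$, at most $4\varepsilon/\eta\le K_0/4$ blocks are wrong. By averaging, there is a fixed $k\in\{K_0+1,\dots,2K_0\}$ for which $a_k$ is decoded correctly with probability at least $\frac23\cdot\frac34=\frac12$.

Suppose the protocol has fewer than $K_0$ rounds. Then Lemma 5 applies to this $k$. With our choice of $N$, its bound is $O\big(\sqrt{\ln(S+T)/(S+T)}\big)$, which is below $1/2$ for large $\kappa_0$. This contradiction proves Theorem 2. $\square$

## 6. Consequences

### Other function classes

**Corollary 7.** Consider minimizing $f_A+f_B$ over the unit ball to expected suboptimality $\delta$, for sufficiently small $\delta$. Define $T_*$ by the table.

| | Class of $f_A$ and $f_B$ | $T_*$ |
|---|---|---|
| (a) | convex and $1$-smooth | $\delta^{-1/2}$ |
| (b) | convex and $1$-Lipschitz | $\delta^{-1}$ |
| (c) | $\frac12\lVert x\rVert^2+\rho(x)$, with $\rho$ convex and $1$-Lipschitz | $\delta^{-1/2}$ |

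Every protocol has cost $S=\Omega(d\min\{d,T_*\})$. If $d\ge CT_*^3\ln(S+T_*)$, it also uses $\Omega(T_*)$ rounds.

*Proof.* We reduce from $\mathsf P(d,\kappa)$ with error $\varepsilon_1=\varepsilon_0/2$. By Markov's inequality, this error gives accuracy $\varepsilon_0$ with probability at least $3/4$, so both theorems apply.

For (a), use the functions $f_i/\kappa$ with $\kappa=\varepsilon_1^2/\delta$.

For the other classes, put $h_i=f_i-\frac12\|\cdot\|^2$ and $G=2\sqrt\kappa$. Define
$$\tilde h_i(x)=\inf_y\{h_i(y)+G\|x-y\|\},\qquad\tilde f_i=\tfrac12\|\cdot\|^2+\tilde h_i.$$
By (1), $\|\nabla h_i(x^\star)\|\le G$. So $\tilde h_i$ is finite, convex and $G$-Lipschitz, and it has $\nabla h_i(x^\star)$ as a subgradient at $x^\star$. Thus $\tilde f_A+\tilde f_B$ is still minimized at $x^\star$, and its suboptimality at $x$ is at least $\|x-x^\star\|^2$.

For (b), use $\tilde f_i/(2G)$, with $\kappa$ chosen so that $2G\delta=\varepsilon_1^2$. For (c), use $\tilde f_i(Gx)/G^2$ with $G^2\delta=\varepsilon_1^2$, and multiply the output by $G$. In each case $\sqrt\kappa=\Theta(T_*)$. $\square$

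Part (b) gives $\Omega(d^2)$ bits as soon as $\delta\le1/d$. The same holds on a cube, the domain used in [2], at accuracy $1/\mathrm{poly}(d)$. To see this, take $\kappa=d^2$, note that $\tilde f_i$ is $O(d)$-Lipschitz on $[-1,1]^d$, and rescale. So the factor $d^2$ in the protocol of Tsitsiklis and Luo is necessary.

Class (c) has the composite form studied in [1]. In high dimension, no protocol with polynomially long messages can therefore improve the order $1/k^2$ of the error after $k$ rounds.

The constant in such a rate must depend on the multiplier of the consensus constraint, which is bounded in class (c). The constants printed in [1] omit it. The proof there takes this multiplier to be zero, which already fails for the two functions $(x\pm1)^2$.

### Networks

Consider $m$ agents communicating over a known sequence of directed or undirected graphs. In each round, every edge carries a $B$-bit message. Each agent holds a $1$-strongly convex, $\kappa$-smooth function, and the sum is minimized in the unit ball.

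Say that the network has *delay* $D$ if there are disjoint sets $\mathcal A$ and $\mathcal B$, each with at least $m/4$ agents, such that information always needs at least $D$ rounds to travel from either set to the other.

**Corollary 8.** Suppose the network has delay $D$, $\kappa\ge2\kappa_0$, and $d\ge C'\kappa T\ln(mBDT)$ for a suitable absolute constant $C'$. Then every algorithm needs $\Omega(DT)$ rounds for a designated agent to output an $\varepsilon$-accurate point with probability $2/3$.

*Proof.* Take an instance of $\mathsf P(d,\kappa/2)$ and write $f_i=\frac12\|\cdot\|^2+h_i$. Following the placement in [8], give each agent in $\mathcal A$ the function
$$\tfrac12\|\cdot\|^2+\frac{m}{2|\mathcal A|}h_A,$$
and similarly for $\mathcal B$. Give all other agents $\frac12\|\cdot\|^2$. These functions are admissible, and their sum is $\frac m2(f_A+f_B)$.

Alice and Bob simulate the algorithm in phases of $D$ rounds. After each phase, they exchange all messages that $\mathcal A$ and $\mathcal B$ sent during it. A message sent by one set cannot affect a message sent by the other in the same phase, and the remaining agents have public inputs. So each party can compute its part of the next phase alone.

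An algorithm with $t\le DT$ rounds thus gives a protocol with $\lceil t/D\rceil$ rounds and cost at most $m^2BDT$. Apply Theorem 2. $\square$

Let $\chi$ bound the ratio of the largest to the smallest positive eigenvalue of the graph Laplacians. Three cases are of particular interest.

- **Static networks.** A path has $\chi=\Theta(m^2)$ and delay $\Theta(m)$. This gives $\Omega(\sqrt{\chi\kappa}\,\log(1/\varepsilon))$ rounds.
- **Time-varying networks.** The star of [9], whose centre cycles through one third of the agents, has $\chi=m$ and delay $\Theta(m)$. This gives $\Omega(\chi\sqrt\kappa\,\log(1/\varepsilon))$ rounds.
- **The $M$-connected networks of [1].** A path whose edges are present only in every $M$-th round has delay $\Theta(mM)$. This gives $\Omega(mM\sqrt\kappa\,\log(1/\varepsilon))$ rounds.

The first two bounds match the rates of the algorithms in [8] and [9]. Those papers proved them for span-restricted methods; here they hold for every algorithm with $B$-bit messages.

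## References

1. E. Yazdandoost Hamedani and N. S. Aybat. A decentralized primal-dual method for constrained minimization of a strongly convex function. arXiv:1908.11835.
2. J. N. Tsitsiklis and Z.-Q. Luo. Communication complexity of convex optimization. *J. Complexity* 3, 1987.
3. D. Alistarh and J. H. Korhonen. Towards tight communication lower bounds for distributed optimisation. NeurIPS 2021.
4. S. Vempala, R. Wang and D. Woodruff. The communication complexity of optimization. SODA 2020.
5. M. Ghadiri, Y. T. Lee, S. Padmanabhan, W. Swartworth, D. Woodruff and G. Ye. Improving the bit complexity of communication for distributed convex optimization. STOC 2024.
6. Z. Li, D. Kovalev, X. Qian and P. Richtárik. Acceleration for compressed gradient descent in distributed and federated optimization. ICML 2020.
7. Y. Arjevani and O. Shamir. Communication complexity of distributed convex learning and optimization. NeurIPS 2015.
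8. K. Scaman, F. Bach, S. Bubeck, Y. T. Lee and L. Massoulié. Optimal algorithms for smooth and strongly convex distributed optimization in networks. ICML 2017.
9. D. Kovalev, E. Gasanov, A. Gasnikov and P. Richtárik. Lower bounds and optimal algorithms for smooth and strongly convex decentralized optimization over time-varying networks. NeurIPS 2021.
10. A communication complexity lower bound for nonuniformly convex consensus optimization. arXiv:2606.12675.
11. Decentralized optimization with cross-coupled mixed affine constraints. arXiv:2609.33021.
12. M. Braverman, E. Hazan, M. Simchowitz and B. Woodworth. The gradient complexity of linear regression. COLT 2020.
13. M. Dereziński, E. N. Epperly and R. A. Meyer. The matrix-vector complexity of $Ax=b$. arXiv:2602.04842.
14. I. G. Macdonald. *Symmetric Functions and Hall Polynomials*, 2nd ed., Chapter I. Oxford, 1995.
15. B. Klartag and O. Regev. Quantum one-way communication can be exponentially stronger than classical communication. STOC 2011.
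16. S. Arunachalam, U. Girish and N. Lifshitz. One clean qubit suffices for quantum communication advantage. arXiv:2310.02406.
17. D. Ellis, G. Kindler, N. Lifshitz and D. Minzer. Product mixing in compact Lie groups. arXiv:2401.15456.
18. P. Diaconis and S. N. Evans. Linear functionals of eigenvalues of random matrices. *Trans. Amer. Math. Soc.* 353, 2001.
19. D. Alistarh, D. Grubic, J. Li, R. Tomioka and M. Vojnovic. QSGD: Communication-efficient SGD via gradient quantization and encoding. NeurIPS 2017.
20. P. Giselsson and S. Boyd. Linear convergence and metric selection for Douglas–Rachford splitting and ADMM. *IEEE Trans. Automat. Control* 62, 2017.
21. N. Nisan and A. Wigderson. Rounds in communication complexity revisited. *SIAM J. Comput.* 22, 1993.
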